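\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spanop}{span}

\title{Uniqueness and nondegeneracy of positive solutions for the Choquard equation in the full subcritical range}
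\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $(-\Delta)^su+u=(I_\alpha*u^p)u^{p-1}$ has exactly one positive $H^s(\R^d)$ solution up to translations, and that this solution is nondegenerate with Morse index one. The result holds for all $d\ge1$, $0<s\le1$, $0\le\alpha<d$ and every $p$ strictly between the two critical exponents. For $s=1$ it settles the remaining case $p<2$, $\alpha\ne2$. For $s<1$ it classifies all positive solutions of the boson star equation and, in every dimension, of the fractional Schr\"odinger equation. The proof slides the dilations of one solution against another in an order defined by weighted ball averages.
\end{abstract}

\section{Introduction and main results}\label{Sec1}

We study the Choquard equation
\begin{equation}\label{eq1.1}
(-\Delta)^su+u=(I_\alpha*|u|^p)|u|^{p-2}u\qquad\text{in }\R^d,
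\end{equation}
which governs the standing waves of the generalized Hartree equation. Here $I_\alpha(x)=|x|^{\alpha-d}$ for $\alpha>0$, and $I_0$ is the Dirac mass, so that $\alpha=0$ gives the pure power $|u|^{2p-2}u$. The parameters satisfy
\begin{equation}\label{eq1.2}
d\ge1,\qquad 0<s\le1,\qquad 0\le\alpha<d,\qquad p>1+\frac\alpha d,\qquad (d-2s)p<d+\alpha.
\end{equation}
For $s=1$ and $\alpha>0$, this is the optimal existence range of Moroz and Van Schaftingen \cite{MVS2013}, whose survey \cite{MVS2017} discusses the problems of uniqueness and nondegeneracy. Gu and Yang \cite{GY2026} solved both for ground states of the mass-critical Hartree equation ($s=1$, $p=2$, $\alpha=d-2$), and for all its positive solutions when $d\ge4$. Still for $s=1$, Fan, Li and Zhang \cite{FLZ2026} treated all positive solutions when $p\ge2$. Xia, Zhang and Zhang \cite{XZZ2026} did so in dimensions $d\ge3$ for $\alpha=2$ and every admissible $p$, and for $\alpha>2$, $p\ge2$. These works leave open the case $p<2$, $\alpha\ne2$. It contains every admissible $p$ when $\alpha\le d-4$ and $\alpha\neq2$. In this paper we prove uniqueness and nondegeneracy in the whole range \eqref{eq1.2}.

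Two kinds of monotonicity are lost outside the known cases. For $p<2$, the effective potential $(I_\alpha*u^p)u^{p-2}$ need not decrease along rays. For $\alpha<2$, the total positivity of the radial Riesz kernel used in \cite{XZZ2026} is not available. We replace monotonicity by a weaker property: the value of a radial function on each sphere is at most a weighted average over the enclosed ball. This property is preserved by all the operators in the problem, and the effective potential has it for every $p$.

We write
\[
\|u\|_{H^s}^2=\|(-\Delta)^{s/2}u\|_2^2+\|u\|_2^2,\qquad
\Dc(u)=\int_{\R^d}(I_\alpha*|u|^p)|u|^p.
\]
A positive solution is a nonzero weak solution $u\ge0$ in $H^s(\R^d)$. A ground state is a nonzero complex $H^s$ solution of least action $\frac12\|u\|_{H^s}^2-\frac1{2p}\Dc(u)$. To a positive solution $u$ we attach
\[
V=I_\alpha*u^p,\qquad F=Vu^{p-1},\qquad W=F/u,\qquad \mathrm d\mu=Vu^p\dd x=Wu^2\dd x,
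\]
and the linearized operators on real $H^s(\R^d)$,
\[
\begin{aligned}
L_+h&=(-\Delta)^sh+h-(p-1)Wh-pu^{p-1}\bigl(I_\alpha*(u^{p-1}h)\bigr),\\
L_-h&=(-\Delta)^sh+h-Wh.
\end{aligned}
\]
The Morse index of $L_+$ is the largest dimension of a subspace on which its form is negative definite.

\begin{theorem}\label{Thm1.1}
Assume \eqref{eq1.2}. Equation \eqref{eq1.1} has a positive, radial, strictly decreasing solution $Q$, and every positive solution is a translate of $Q$. At $u=Q$, the operator $L_+$ has Morse index one, and
\[
\ker L_+=\spanop\{\partial_{x_1}Q,\ldots,\partial_{x_d}Q\},\qquad \ker L_-=\spanop\{Q\}.
\]
The ground states are the functions $e^{i\theta}Q(\cdot-y)$ with $\theta\in\R$ and $y\in\R^d$.
\end{theorem}

Theorem~\ref{Thm1.1} contains \cite[Theorem~1.1]{GY2026} and the uniqueness and nondegeneracy theorems of \cite{FLZ2026,XZZ2026}. Its proof uses none of them. We single out two fractional cases, obtained by taking $\alpha=0$ and $(d,s,\alpha,p)=(3,\frac12,2,2)$.

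\begin{corollary}\label{Cor1.2}
Each of the following equations has exactly one positive finite-energy solution up to translations, and this solution is nondegenerate with Morse index one:
\begin{enumerate}
\item[(i)] $(-\Delta)^su+u=u^\sigma$ in $\R^d$, where $d\ge1$, $0<s<1$, $\sigma>1$ and $(d-2s)\sigma<d+2s$;
\item[(ii)] $\sqrt{-\Delta}\,u+u=(|x|^{-1}*u^2)u$ in $\R^3$.
\end{enumerate}
\end{corollary}

Frank and Lenzmann \cite{FL2013} and Frank, Lenzmann and Silvestre \cite{FLS2016} proved (i) among solutions of Morse index one, and Chen, Guo, Wei and Yu \cite{CGWY2026} proved (ii) among ground states. Without a spectral or variational hypothesis, the uniqueness results for (i) with $s$ away from one that are known to us concern $d=1$ \cite{AT1991,FW2023,JZZ2026}.

To describe the proof, fix a radial positive solution $u$. For a radial function $g$, set
\begin{equation}\label{eq1.3}
[g]_R=\frac1{\mu(B_R)}\int_{B_R}g\dd\mu,\qquad
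\Hc g(R)=[g]_R-g(R),\qquad \Cc=\{g:\Hc g\ge0\}.
\end{equation}
The cone $\Cc$ contains the nonincreasing functions. Given a second radial solution $\tilde u$, consider $w_\lambda=\tilde u(\lambda\cdot)/u$. This quotient lies in $\Cc$ for large $\lambda$, and a contact argument shows that it cannot leave $\Cc$ while $\lambda>1$. Hence $\tilde u/u\in\Cc$, so $\tilde u/u$ is maximal at the origin. Exchanging the two solutions gives uniqueness. No continuation in the parameters is involved. When $\tilde u=u$, the derivative of $w_\lambda$ at $\lambda=1$ provides a strict supersolution for the linearized problem in the order of $\Cc$. This gives the Morse index and radial nondegeneracy.

The contact argument needs the strict inequality $\Hc(-1/W)>0$. For $p<2$ we derive it from the following shape property, which we prove for each radial positive solution before uniqueness is known.

\begin{theorem}\label{Thm1.3}
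Assume \eqref{eq1.2}. Then $\log Q$ is a convex function of $|x|^2$.
\end{theorem}

We close with the earlier literature and the ideas we take from it. The case $s=1$, $\alpha=0$ is Kwong's theorem \cite{Kwong1989}. For the Newton kernel and $p=2$, see \cite{Lieb1977,Lenzmann2009,KLR2009,MaZhao2010}; perturbative results are in \cite{Xiang2016,Seok2019,Li2022}. Cumulative variables, a modulus argument in a transformed variable, and comparison with the dilation mode appear in \cite{GY2026}. The measure $\mu$ and the cone of monotone functions are used in \cite{FLZ2026,XZZ2026}. The formulation through Markov operators and the total positivity in Lemma~\ref{Lem2.1}(ii) appear in \cite{XZZ2026}. Our symmetry proof is the moving-plane argument of \cite{FLZ2026}, put in the integral form of \cite{CLO2006} so as to cover $s<1$. The decay analysis follows the pattern of \cite{MVS2013,FLS2016,XZZ2026}. The continuity argument in $\lambda$ is modelled on the sliding method \cite{BN1991}, and the isometry property of $\Hc$ is a weighted form of a classical fact about the Ces\`aro operator \cite{BHS1965}. To our knowledge, the invariance of $\Cc$, the sliding argument in this cone and Theorem~\ref{Thm1.3} are new.

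Section~\ref{Sec2} treats the kernels and the basic properties of positive solutions. Section~\ref{Sec3} deals with odd perturbations and logarithmic convexity, and Section~\ref{Sec4} with the cone $\Cc$. Section~\ref{Sec5} completes the proofs of the theorems.

\section{The kernels and the positive solutions}\label{Sec2}

From now on \eqref{eq1.2} is in force. Put $\gamma=d-\alpha$ and $q=2dp/(d+\alpha)$, so that $q>2$ and $(d-2s)q<2d$. We identify radial functions with their profiles and distinguish
\[
\text{case A: }\ \alpha=0\ \text{ or }\ p\ge2,\qquad\qquad\text{case B: }\ \alpha>0\ \text{ and }\ p<2.
\]

For $\omega,\kappa>0$, let $G_\omega$ and $Y_\kappa$ be the kernels of $((-\Delta)^s+\omega)^{-1}$ and $(\kappa-\Delta)^{-1}$, and put $G=G_1$. Then
\begin{equation}\label{eq2.1}
G_\omega=\int_0^\infty Y_\kappa\dd\rho_\omega(\kappa),\qquad
\mathrm d\rho_\omega=\frac{\sin\pi s}{\pi}\,\frac{\kappa^s\dd\kappa}{|\omega+e^{i\pi s}\kappa^s|^2}\quad(s<1),
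\end{equation}
by Kato's formula \cite{Kato1960}, while $\rho_\omega$ is the Dirac mass at $\omega$ if $s=1$. Thus $G_\omega$, like $I_\alpha$ for $\alpha>0$, is a positive mixture of heat kernels. These kernels are therefore positive, strictly decreasing and positive definite. We also use the following standard consequences of \eqref{eq2.1}; compare \cite[Appendix~C]{FLS2016}.
\begin{itemize}
\item $\int G_\omega=1/\omega$, $G\in L^r$ for $r>1$ close to one, and $G\le C|x|^{2s-d}$ if $d>2s$.
\item If $s<1$, then $|x|^{d+2s}G_\omega(x)\to c_*\omega^{-2}$ at infinity, with $c_*>0$, and each derivative of $G$ is $O(|x|^{-d-2s})$ there.
\item If $s=1$, then $\log G_\omega(x)\sim-\sqrt\omega\,|x|$ at infinity. In this case we put $c_*=0$.
\end{itemize}
To treat $s=1$ and $s<1$ together, set $k_\Lambda=\Lambda^2G_\Lambda$ and
\begin{equation}\label{eq2.2}
D_\Lambda f(x)=\int_{\R^d}k_\Lambda(x-y)\bigl(f(x)-f(y)\bigr)\dd y=\Lambda G_\Lambda*(-\Delta)^sf(x).
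\end{equation}
If $f$ and $(-\Delta)^sf$ are bounded and continuous, then $D_\Lambda f\to(-\Delta)^sf$ boundedly and locally uniformly as $\Lambda\to\infty$.

For a radial kernel $K$, let $a_K(r,t)=a_K(t,r)$ be the mean of $K(x-y)$ over $|x|=r$, $|y|=t$. For radial $f$ we have $K*f(r)=\int a_K(r,|y|)f(y)\dd y$.

\begin{lemma}\label{Lem2.1}
\textup{(i)} If $K=G_\omega$, or $K=I_\alpha$ with $0<\alpha\le2$, then $a_K(r,t)$ is nondecreasing in $r\in[0,t)$.

\smallskip\noindent
\textup{(ii)} If $K=I_\alpha$ with $\alpha>2$ and $0<r<R$, then $a_K(r,t)/a_K(R,t)$ is nonincreasing in $t>0$.

\smallskip\noindent
\textup{(iii)} If $\Xi\in C_b^2(\R^d)$, $\Xi\ge0=\Xi(0)$ and $\Xi\not\equiv0$, then $\Delta(G_\omega*\Xi)(0)>0$.
\end{lemma}

\begin{proof}
In (i), $K$ is subharmonic away from the origin, by \eqref{eq2.1} or by $\Delta|x|^{-\gamma}=\gamma(2-\alpha)|x|^{-\gamma-2}$. Hence $a_K(|x|,t)$ is a radial subharmonic function in $B_t$.

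In (ii), $\gamma<d-2$, so $a_K$ is $C^1$ on $(0,\infty)^2$ and strictly superharmonic in each variable. Write $a_K(r,t)=t^{-\gamma}A(\log(r/t))$ and $\xi=-A'/A$. We must show that $\xi$ is nondecreasing. Superharmonicity gives $\xi>0$, and symmetry gives $\xi(z)+\xi(-z)=\gamma$. Thus $0<\xi<\gamma$, and it suffices to consider $z<0$. There the equality of the Laplacians of $a_K$ in its two variables reads
\[
(1-e^{2z})\xi'=\xi(\xi-d+2)+e^{2z}(\gamma-\xi)(\xi+\alpha-2).
\]
At a zero of $\xi'$, differentiation gives $(1-e^{2z})\xi''=2e^{2z}(\gamma-\xi)(\xi+\alpha-2)>0$. So $\xi'$ cannot reach zero from above. Since $\xi>0$ and $\xi(-\infty)=0$, the derivative is positive at arbitrarily negative points, and hence on all of $(-\infty,0)$.

For (iii), use $Y_\kappa*\Delta\Xi=\kappa Y_\kappa*\Xi-\Xi$ and \eqref{eq2.1} to get $\Delta(G_\omega*\Xi)(0)=\int\kappa(Y_\kappa*\Xi)(0)\dd\rho_\omega(\kappa)$.
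\end{proof}

Let $\Sigma$ be an open half-space, $\bar x$ the reflection of $x$ in $\partial\Sigma$, and $f$ odd under this reflection. For $K=G$, or $K=I_\alpha$ with $\alpha>0$,
\begin{equation}\label{eq2.3}
K*f(x)=\int_\Sigma\bigl(K(x-y)-K(\bar x-y)\bigr)f(y)\dd y,\qquad x\in\Sigma,
\end{equation}
and the kernel in this formula is positive and at most $K(x-y)$.

If $u$ is a positive solution, the Sobolev and Hardy--Littlewood--Sobolev inequalities give $u\in L^q$, $V\in L^{2d/\gamma}$ and $F\in L^{q'}$. In particular, $\mu$ is finite and $u=G*F>0$.

\begin{lemma}\label{Lem2.2}
The quotient $\Dc(u)/\|u\|_{H^s}^{2p}$ attains its maximum at a positive solution. Every positive solution is radial and nonincreasing about some point.
\end{lemma}

\begin{proof}
By rearrangement, there is a maximizing sequence of nonnegative, radial, nonincreasing functions of unit norm. They are bounded by $C|x|^{-d/2}$, so a subsequence converges in $L^q$. The limit is a maximizer, and a multiple of it solves \eqref{eq1.1}.

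Now let $u$ be any positive solution. The symmetric kernel $W(x)^{1/2}G(x-y)W(y)^{1/2}$ fixes the positive function $W^{1/2}u$. By the Schur test and duality,
\begin{equation}\label{eq2.4}
\|W^{1/2}f\|_{H^{-s}}\le\|f\|_2,\qquad \|W^{1/2}h\|_2\le\|h\|_{H^s}.
\end{equation}
Fix a unit vector $e$. Let $\Sigma_t=\{x\cdot e>t\}$, let $f^t$ be the reflection of $f$ in $\partial\Sigma_t$, and put $\phi=(u-u^t)_+\one_{\Sigma_t}$ and $\Omega_t=\{\phi>0\}$. By \eqref{eq2.3}, $V-V^t\le pI_\alpha*(u^{p-1}\phi)$ in $\Sigma_t$. Convexity of $u^{p-1}$ or $u^{2p-1}$ in case A, and concavity of $u^{p-1}$ in case B, then give
\[
F-F^t\le\Theta:=p(u+u^t)^{p-1}I_\alpha*(u^{p-1}\phi)+\widetilde W\phi\qquad\text{in }\Sigma_t,
\]
where $\widetilde W=(2p-1)W$ in case A and $\widetilde W=(p-1)W^t$ in case B. Hence $0\le\phi\le\psi:=G*\Theta$.

The first term of $\Theta$ has $L^{q'}$ norm at most $C\|u\|_{L^q(\Omega_t)}^{p-1}\|\phi\|_q$. In case A we have $W\in L^{q/(q-2)}$, and the second term has $L^{q'}$ norm at most $C\|W\|_{L^{q/(q-2)}(\Omega_t)}\|\phi\|_q$. In case B, \eqref{eq2.4} bounds its $H^{-s}$ norm by $(p-1)\|(W^t)^{1/2}\phi\|_2$, which is finite because $\phi\le|u-u^t|$. Thus $\psi\in H^s$. Using $\phi\le\psi$ and \eqref{eq2.4} again, we obtain
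\[
\|\psi\|_{H^s}\le\Bigl(C\|u\|_{L^q(\Omega_t)}^{p-1}+\varepsilon_t\Bigr)\|\psi\|_{H^s},\qquad
\varepsilon_t=\begin{cases}C\|W\|_{L^{q/(q-2)}(\Omega_t)}&\text{in case A},\\ p-1&\text{in case B}.\end{cases}
\]
So $\phi=0$ whenever the norms over $\Omega_t$ are small, and in particular for large $t$.

Let $t_0$ be the infimum of those $t$ beyond which $\phi$ always vanishes. It is finite, since a nonzero $L^2$ function cannot be monotone in the direction $e$. At $t_0$ we have $u\le u^{t_0}$, and hence $F\le F^{t_0}$, in $\Sigma_{t_0}$. By \eqref{eq2.3}, either $u=u^{t_0}$ or $u<u^{t_0}$ almost everywhere there. In the second case $\one_{\Omega_t}\to0$ locally in measure as $t\uparrow t_0$, which contradicts the definition of $t_0$. Thus $u$ is symmetric and monotone about a hyperplane normal to each $e$. Since $u$ is not periodic, all these hyperplanes contain the intersection point of the $d$ coordinate ones.
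\end{proof}

We call a positive solution \emph{centered} if it is radial about the origin. Let $m_1=\gamma/(2-p)$ in case B and $m_1=\infty$ in case A. Let $m_2=d+2s$ if $s<1$ and $m_2=\infty$ if $s=1$. Put $m=\min\{m_1,m_2\}$, and note that $m>d$ by \eqref{eq1.2}. When $m<\infty$, let $\iota_j=1$ if $m=m_j$ and $\iota_j=0$ otherwise.

\begin{lemma}\label{Lem2.3}
Let $u$ be a centered positive solution.

\smallskip\noindent
\textup{(i)} The functions $u$, $V$, $F$ and $W$ are bounded and continuous. If $m=\infty$, then $\log u(x)\sim-|x|$ at infinity. If $m<\infty$, then $|x|^mu(x)\to\ell\in(0,\infty)$, where
\begin{equation}\label{eq2.5}
\ell=\iota_1\|u\|_p^p\,\ell^{p-1}+\iota_2c_*\|u\|_1.
\end{equation}

\noindent
\textup{(ii)} Each $f\in\{u,u^p,V,F\}$ is of class $C^2$, satisfies $|\nabla f|+|\nabla^2f|\le Cf$, and has $f'(r)<0$ for $r>0$. Moreover, $\Delta u(0)<0$.
\end{lemma}

\begin{proof}
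The functions $V$ and $F$ are radial and nonincreasing. We first show that $u$ is bounded. If $d\le2s$, then $u$, $V$ and $F$ lie locally in every $L^r$ with $r<\infty$, and $u=G*F$ is bounded. If $d>2s$, monotonicity and the Sobolev inequality give $u\le C|x|^{-\nu}$ in $B_1$ with $\nu=\nu_0:=(d-2s)/2$. Such a bound with $0<\nu\le\nu_0$ gives, up to logarithmic factors, $V\le C|x|^{-(p\nu-\alpha)_+}$ and then $u\le C|x|^{-\max\{\nu',0\}}$ in $B_1$, where
\[
\nu-\nu'=\min\{\alpha+2s-2(p-1)\nu,\ 2s-(p-2)\nu\}.
\]
By \eqref{eq1.2}, both affine functions on the right are positive at $0$ and at $\nu_0$. Finitely many steps therefore give $u\in L^\infty$. It follows that $u$, $V$ and $F$ are bounded and continuous and tend to zero at infinity. Also $u\ge cG*\one_{B_1}$.

In case A, $W\to0$ at infinity. For $0<\varepsilon<1$ and large $M$, this gives
\[
u=G_{1-\varepsilon}*(F-\varepsilon u)\le CG_{1-\varepsilon}*\one_{B_M}.
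\]
Hence $\log u\sim-|x|$ if $s=1$, and $u\asymp(1+|x|)^{-m}$ if $s<1$.

In case B, Young's inequality gives $F\le(p-1)u+(2-p)V^{1/(2-p)}$, so
\begin{equation}\label{eq2.6}
u\le(2-p)G_{2-p}*V^{1/(2-p)}.
\end{equation}
Suppose $u\le C(1+|x|)^{-\nu}$ with $\nu\ge d/2$, as is true for $\nu=d/2$. Then $p\nu>\alpha$. If $p\nu<d$, we get $V\le C(1+|x|)^{\alpha-p\nu}$, and \eqref{eq2.6} improves $\nu$ to $\min\{(p\nu-\alpha)/(2-p),m_2\}$. The first entry exceeds $\nu$ by at least $(d(p-1)-\alpha)/(2-p)>0$. If $p\nu=d$, we first decrease $\nu$ slightly. After finitely many steps $p\nu>d$. Then $|x|^\gamma V\to\|u\|_p^p$, and \eqref{eq2.6} gives $u\le C(1+|x|)^{-m}$. Conversely, monotonicity of $F$ gives
\[
u(x)\ge F(x)\int_{B_{|x|}}G(x-y)\dd y\ge cF(x)\qquad(|x|\ge1).
\]
Thus $W$ is bounded and $u\ge cV^{1/(2-p)}$. Together with $u\ge cG*\one_{B_1}$, this proves $u\asymp(1+|x|)^{-m}$.

Let $m<\infty$, in either case. Split $G*F(x)$ into the regions $|x-y|\le M$, $|y|\le M$ and the rest. Both $G$ and $F$ are integrable and $O(|x|^{-m})$ at infinity, so the last region contributes at most $\varepsilon_M|x|^{-m}$, with $\varepsilon_M\to0$ as $M\to\infty$. Since $\|F\|_1=\|u\|_1$, the upper limit of $|x|^mu$ satisfies \eqref{eq2.5} with $\le$, and the lower limit satisfies it with $\ge$. The right side of \eqref{eq2.5} divided by $\ell$ is strictly decreasing in $\ell$, because $\iota_1=1$ only when $p<2$. So the two limits agree. This proves (i).

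The derivative bounds for $u$ imply those for $u^p$, $V$ and $F$. If $s=1$, apply the Harnack and gradient estimates on unit balls to $\Delta u=(1-W)u$. They give $|\nabla u|\le Cu$, hence $|\nabla W|\le CW$, and Schauder estimates give the rest. If $s<1$, let $C^\kappa_m$ be the space with norm $\sup_x(1+|x|)^m\|f\|_{C^\kappa(B_1(x))}$. Since $u\asymp(1+|x|)^{-m}$, the inclusion $u\in C_m^\kappa$ implies $F\in C_m^\kappa$. A cutoff splits $G$ into a compactly supported kernel, whose Fourier transform is a symbol of order $-2s$, and a smooth kernel whose derivatives are all $O((1+|x|)^{-d-2s})$. Hence convolution with $G$ maps $C^\kappa_m$ into $C^{\kappa'}_m$ for $\kappa'<\kappa+2s$. Iteration from $\kappa=0$ gives $u\in C^2_m$.

Finally, \eqref{eq2.3} applied to $\partial_{x_1}F$ and $\partial_{x_1}u^p$ gives $u'<0$ and $V'<0$. Lemma~\ref{Lem2.1}(iii) with $\Xi=F(0)-F$ gives $\Delta u(0)<0$.
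\end{proof}

\section{Odd perturbations and logarithmic convexity}\label{Sec3}

In the rest of the paper, $u$ is a centered positive solution. On real $L^2(\mu)$ define
\[
\Pc g=\frac{I_\alpha*(u^pg)}V,\qquad \Rc g=\frac{G*(Fg)}u,\qquad \Mc=p-1+p\Pc,\qquad \Tc=\Rc\Mc.
\]
The operators $\Pc$ and $\Rc$ are symmetric, preserve positivity and fix constants, so they are contractions. Their forms are nonnegative. Consequently $\Tc$ is self-adjoint and nonnegative for the equivalent inner product $\ip{\Mc\,\cdot}{\cdot}_\mu$. Note that
\begin{equation}\label{eq3.1}
L_+h=(-\Delta)^sh+h-F\Mc(h/u).
\end{equation}
We shall use the following version of the Schur test for two different orders.

\begin{lemma}\label{Lem3.1}
Let $X\subset L^2(\mu)$ be a closed subspace invariant under $\Pc$ and $\Rc$. Suppose that $X$ is identified isometrically with a real $L^2$ space in which $\Pc$ and $\Rc$ preserve positivity. In the order of that space, let $\vartheta\in X$ satisfy $\vartheta>0$ almost everywhere and $\Tc\vartheta\le\vartheta$. Then the spectrum of $\Tc$ on $X$ lies in $[0,1]$. If $g\in X$ and $0\le g\le\Tc g$, then
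\[
\Tc g=g,\qquad\ip{\Mc g}{\vartheta-\Tc\vartheta}_\mu=0.
\]
\end{lemma}

\begin{proof}
If $|g|\le C\vartheta$, then $|\Tc^ng|\le C\vartheta$ for all $n$, so the spectral measure of $g$ is supported in $[0,1]$. Such $g$ are dense. For the second assertion, observe that
\[
0\le\ip{\Mc\vartheta}{\Tc g-g}_\mu=-\ip{\Mc g}{\vartheta-\Tc\vartheta}_\mu\le0
\]
and that $\Mc\vartheta\ge(p-1)\vartheta>0$.
\end{proof}

For a unit vector $e$, let $X_e$ consist of the functions in $L^2(\mu)$ that are odd under reflection in $e^\perp$. We order $X_e$ by restriction to $\{x\cdot e>0\}$.

\begin{lemma}\label{Lem3.2}
Lemma~\ref{Lem3.1} applies on $X_e$ with $\vartheta=-\partial_eu/u$. The fixed points of $\Tc$ in $X_e$ are the multiples of this function.
\end{lemma}

\begin{proof}
By \eqref{eq2.3}, $\Pc$ preserves positivity on $X_e$ and $\Rc$ improves it. By Lemma~\ref{Lem2.3}, $\vartheta$ is bounded and positive in the half-space. Differentiating $u=G*F$ gives $\Tc\vartheta=\vartheta$. If $\Tc g=g$, then $|g|\le\Tc|g|$. Hence $|g|$, $g_+$ and $g_-$ are fixed by $\Tc$. Since $\Tc$ improves positivity, one of $g_\pm$ vanishes. A fixed point orthogonal to $\vartheta$ is therefore zero.
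\end{proof}

Call $f$ \emph{admissible} if it is positive, radial, nonincreasing, of class $C^2$, and $|\nabla f|+|\nabla^2f|\le Cf$. For such $f$ put
\[
\tau_f=-\frac{f'}{rf},\qquad
\Psi_f=x_1f\tau_f'=\frac{x_1}r\left(\frac{f'^2}f-f''+\frac{f'}r\right),\qquad
\Psi_f^+=x_1f(\tau_f')_+.
\]
Then $\Psi_f$ is continuous, odd in $x_1$, and bounded by $Cf$. The function $\log f$ is convex in $r^2$ exactly when $\Psi_f^+=0$.

\begin{lemma}\label{Lem3.3}
Let $f$ be admissible and integrable, and let $K=G$, or $K=I_\alpha$ with $\alpha>0$. Then $\Psi^+_{K*f}\le K*\Psi_f^+$ in $\{x_1>0\}$, with strict inequality unless $\Psi_f^+\equiv0$.
\end{lemma}

\begin{proof}
The functions $f_t=e^{t\Delta}f$ are admissible with the same constant. Write $\tau=\tau_{f_t}\ge0$ and $\Psi=\Psi_{f_t}$. From $\partial_t\log f_t=-d\,\tau-r\tau'+r^2\tau^2$ we obtain
\[
\partial_t\tau=\tau''+\Bigl(\frac{d+1}r-2r\tau\Bigr)\tau'-2\tau^2.
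\]
Differentiate in $r$ and use $\Delta(x_1\phi)=x_1(\phi''+(d+1)\phi'/r)$ for radial $\phi$. The result is
\[
(\partial_t-\Delta)\Psi=-\Bigl(\frac{d+1}{r^2}+4\tau+2r\tau'\Bigr)\Psi.
\]
In $\{x_1>0\}$, the right side is negative wherever $\Psi>0$. The function $\Psi$ is bounded, continuous up to $t=0$, and zero on $\{x_1=0\}$. The maximum principle gives $\Psi\le e^{t\Delta}\Psi_f^+$ in the half-space. If $\Psi_f^+\not\equiv0$, the right side is positive for $t>0$. Equality at a point would then be an interior maximum of a strict subsolution, so $\Psi_+<e^{t\Delta}\Psi_f^+$.

Now write $U=K*f=\int f_t\dd\pi(t)$ with a positive measure $\pi$ on $(0,\infty)$. Differentiating $\tau_UU=\int\tau_{f_t}f_t\dd\pi$ gives
\[
U\tau_U'=\int f_t\tau_{f_t}'\dd\pi-r\left(\int f_t\tau_{f_t}^2\dd\pi-U\tau_U^2\right)\le\int f_t\tau_{f_t}'\dd\pi
\]
by the Cauchy--Schwarz inequality. Multiply by $x_1$ and insert the bound for $\Psi_+$.
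\end{proof}

\begin{proposition}\label{Prop3.4}
The function $\log u$ is convex in $r^2$.
\end{proposition}

\begin{proof}
The function $g=x_1(\tau_u')_+$ is bounded and odd in $x_1$. We work in $\{x_1>0\}$. Since $\tau_{u^p}=p\tau_u$, Lemma~\ref{Lem3.3} gives $x_1(\tau_V')_+\le p\Pc g$; for $\alpha=0$ this is an identity. Since $\tau_F=\tau_V+(p-1)\tau_u$, it follows that $\Psi_F^+\le F\Mc g$. A second application of Lemma~\ref{Lem3.3} yields
\[
ug=\Psi_u^+\le G*\Psi_F^+\le u\,\Tc g.
\]
If $g\not\equiv0$, then $\Psi_F^+\not\equiv0$ and the first inequality is strict. But Lemmas~\ref{Lem3.1} and \ref{Lem3.2} force $\Tc g=g$. Hence $g=0$.
\end{proof}

The next inequality takes the place of the monotonicity of $W$.

\begin{proposition}\label{Prop3.5}
For every $R>0$,
\[
W(R)\int_{B_R}u^2<\int_{B_R}Wu^2.
\]
Equivalently, $\Hc(-1/W)(R)>0$.
\end{proposition}

\begin{proof}
Let $\tau=\tau_u(R)>0$ and $\Gamma(r)=u(R)e^{-\tau(r^2-R^2)/2}$. By Proposition~\ref{Prop3.4}, $z=u/\Gamma$ satisfies $z\ge1=z(R)$. Consider
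\[
E(x)=\frac{D_\Lambda u}u-\frac{D_\Lambda\Gamma}\Gamma
=\frac1{u(x)}\int k_\Lambda(x-y)\Gamma(y)\bigl(z(x)-z(y)\bigr)\dd y,
\]
and write $E=E_1+E_2$, where $E_1$ comes from $y\in B_R$. Then $E_1(R)\le0$, while
\[
\int_{B_R}u^2E_1=\frac12\iint_{B_R\times B_R}k_\Lambda(x-y)\Gamma(x)\Gamma(y)\bigl(z(x)-z(y)\bigr)^2\dd x\dd y\ge0.
\]
For $r<R<t$, Lemma~\ref{Lem2.1}(i) and the decrease of $u$ give, with $a=a_{k_\Lambda}$,
\[
\frac{a(r,t)}{u(r)}\bigl(z(r)-z(t)\bigr)\ge\frac{a(r,t)}{u(r)}\bigl(1-z(t)\bigr)\ge\frac{a(R,t)}{u(R)}\bigl(1-z(t)\bigr).
\]
Hence $E_2\ge E_2(R)$ in $B_R$, and so $\int_{B_R}u^2(E-E(R))\ge0$. As $\Lambda\to\infty$, $E$ tends to $W-1-(-\Delta)^s\Gamma/\Gamma$.

It remains to check that $(-\Delta)^s\Gamma/\Gamma$ is strictly decreasing in $r$. For $s=1$ it equals $d\,\tau-\tau^2r^2$. For $s<1$, use $(-\Delta)^s=c\int_0^\infty(1-e^{t\Delta})t^{-1-s}\dd t$ with $c>0$, together with
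\[
\frac{e^{t\Delta}\Gamma}\Gamma=(1+2t\tau)^{-d/2}\exp\left(\frac{t\tau^2r^2}{1+2t\tau}\right).
\]
The equivalent form follows from $[1/W]_R=\int_{B_R}u^2\big/\int_{B_R}Wu^2$.
\end{proof}

\section{The cone of ball averages}\label{Sec4}

We use the notation \eqref{eq1.3}, and write $[g]_\infty$ for the mean over $\R^d$. Let $X_0$ be the space of radial functions in $L^2(\mu)$ with mean zero.

\begin{lemma}\label{Lem4.1}
Let $f$ and $g$ be radial and locally bounded.

\smallskip\noindent
\textup{(i)} If $g\in\Cc$ is continuous, then $g(t)\le[g]_t\le[g]_R\le g(0)$ for $t\ge R>0$.

\smallskip\noindent
\textup{(ii)} We have $[fg]_R-[f]_R[g]_R=[\Hc f\,\Hc g]_R$. In particular, if $g\in\Cc$ and $b\ge0$ is radial, nondecreasing and $\mu$-integrable on $B_R$, then
\begin{equation}\label{eq4.1}
[bg]_R\le[b]_R[g]_R.
\end{equation}

\noindent
\textup{(iii)} If $f,g\in\Cc$ are nonnegative, then $fg\in\Cc$, and $g^\kappa\in\Cc$ for $\kappa\ge1$.

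\smallskip\noindent
\textup{(iv)} The map $\Hc$ is an isometry of $X_0$ onto $L^2_{\mathrm{rad}}(\mu)$. If $k\in C_c(0,\infty)$, then $\Hc^{-1}k$ is bounded and continuous.
\end{lemma}

\begin{proof}
Put $n(R)=\mu(B_R)$. Then $\partial_R[g]_R=-(n'/n)\Hc g$, which gives (i). The function $n(R)([fg]_R-[f]_R[g]_R)$ vanishes at zero and has derivative $n'\,\Hc f\,\Hc g$. This proves the identity in (ii). Inequality \eqref{eq4.1} follows after truncating $b$. Part (iii) follows from (ii) and Jensen's inequality.

Letting $R\to\infty$ in (ii) shows that $\Hc$ is isometric on the bounded elements of $X_0$, and hence on $X_0$. For $k\in C_c(0,\infty)$, the function
\[
g(r)=-k(r)+\int_r^\infty k(t)\frac{n'(t)}{n(t)}\dd t
\]
satisfies $[g]_r=g(r)+k(r)$. Thus $g\in X_0$ and $\Hc g=k$. The range of $\Hc$ is closed and dense.
\end{proof}

\begin{proposition}\label{Prop4.2}
If $g\in\Cc$ is bounded and continuous, then $\Pc g\in\Cc$ and $\Rc g\in\Cc$. Moreover, $\Hc\Rc(-1/W)(R)>0$ for every $R>0$.
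\end{proposition}

\begin{proof}
Fix $R>0$. For $\alpha=0$, the operator $\Pc$ is the identity. We first treat $\Rc$, together with $\Pc$ for $0<\alpha\le2$. Both have the form
\[
\Sc g(r)=\int\frac{a_K(r,|y|)}{U(r)U(y)}\,g(y)\dd\mu(y),\qquad (K,U)=(G,u)\ \text{ or }\ (I_\alpha,V),
\]
where $U$ is strictly decreasing and Lemma~\ref{Lem2.1}(i) applies to $K$. Therefore $\Sc$ maps a nonnegative radial function that vanishes in $B_R$ to a function that is nondecreasing on $[0,R]$. The image is strictly increasing there unless the function is zero.

Subtract a constant so that $[g]_R=0$, and write $g=g_1+g_2$ with $g_1=g\one_{B_R}$. By Lemma~\ref{Lem4.1}(i), $g_2\le0$, so $\Hc\Sc g_2(R)\ge0$. By symmetry of $\Sc$ and \eqref{eq4.1},
\[
[\Sc g_1]_R=[g\,\Sc\one_{B_R}]_R=-[g\,\Sc\one_{\R^d\setminus B_R}]_R\ge0.
\]
Since $a_K(R,t)/U(t)$ is nondecreasing in $t<R$, \eqref{eq4.1} also gives $\Sc g_1(R)\le0$. Thus $\Hc\Sc g(R)\ge0$.

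The same argument applies to $\Sc=\Rc$ and $g=-1/W$, since $Fg=-u$ is bounded. In that case Proposition~\ref{Prop3.5} gives $g_2<0$ outside $\overline{B_R}$, and the inequality is strict.

Now let $\alpha>2$ and $a=a_{I_\alpha}$. By symmetry of $\Pc$,
\[
\Hc\Pc g(R)=\int g\zeta\dd\mu,\qquad
\zeta(t)=\frac{\Pc\one_{B_R}(t)}{\mu(B_R)}-\frac{a(R,t)}{V(R)V(t)}.
\]
The function $\zeta$ has mean zero and is less than $1/\mu(B_R)$. It is bounded, since $a(R,t)\le C(1+t)^{-\gamma}\le C'V(t)$. For $0\le c<1/\mu(B_R)$, the expression
\[
\frac{V(t)(\zeta(t)-c)}{a(R,t)}
=\Bigl(\frac1{\mu(B_R)}-c\Bigr)\int_{|x|<R}\frac{a(|x|,t)}{a(R,t)}u^p\dd x
-c\int_{|x|>R}\frac{a(|x|,t)}{a(R,t)}u^p\dd x-\frac1{V(R)}
\]
is nonincreasing in $t$, by Lemma~\ref{Lem2.1}(ii). Hence $\zeta_+$ is nonincreasing, and $\Hc\zeta\ge0$ where $\zeta>0$. Since $\zeta$ has mean zero, it also follows that $[\zeta]_t\ge0$ for all $t$. So $\Hc\zeta\ge0$ where $\zeta\le0$ as well. Lemma~\ref{Lem4.1}(iv) now gives $\int g\zeta\dd\mu=\int\Hc g\,\Hc\zeta\dd\mu\ge0$.
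\end{proof}

\section{Uniqueness and the full linearized kernel}\label{Sec5}

Let $\tilde u$ be a second centered positive solution, possibly equal to $u$. The measure $\mu$, the cone and the operators still refer to $u$. For $\lambda\ge1$ set
\[
\beta=\frac{2s+\alpha}{2p-2},\qquad\omega=\lambda^{2s},\qquad
v=v_\lambda=\lambda^\beta\tilde u(\lambda\cdot),\qquad w=w_\lambda=v/u.
\]
Then $(-\Delta)^sv+\omega v=(I_\alpha*v^p)v^{p-1}$. Let $\lambda>1$. By Lemma~\ref{Lem2.3}, $w$ is bounded and of class $C^2$. It has a limit $w_\infty$ at infinity, locally uniformly in $\lambda$. This limit is continuous in $\lambda$, and it is zero if $m=\infty$ and positive otherwise. With $\chi=\Pc(w^p)$, the equations for $u$ and $v$ give
\begin{equation}\label{eq5.1}
\Ac w+w+(\omega-1)\frac wW=\chi w^{p-1},\qquad
\Ac w=\frac{(-\Delta)^sv-w(-\Delta)^su}F.
\end{equation}
By \eqref{eq2.2}, $\Ac w$ is the locally uniform limit of
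\[
\Ac_\Lambda w(x)=\frac{D_\Lambda v-wD_\Lambda u}F=\frac1{F(x)}\int k_\Lambda(x-y)u(y)\bigl(w(x)-w(y)\bigr)\dd y.
\]
We show that $w$ cannot touch the boundary of $\Cc$ at a positive radius, at the origin, or at infinity.

\begin{proposition}\label{Prop5.1}
Suppose $\lambda>1$ and $w\in\Cc$. Then
\[
\textup{(a)}\ \ \Hc w(R)>0\ \text{ for all }R>0,\qquad
\textup{(b)}\ \ \Delta w(0)<0,\qquad
\textup{(c)}\ \ w_\infty<[w]_\infty.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem4.1}(iii) and Proposition~\ref{Prop4.2}, $w^p$ and $\chi$ lie in $\Cc$. Let $\delta=0$ in case A and $\delta=p-1\in(0,1)$ in case B. Dividing \eqref{eq5.1} by $w^\delta$ gives
\begin{equation}\label{eq5.2}
w^{-\delta}\Ac w+w^{1-\delta}+(\omega-1)\frac{w^{1-\delta}}W=\chi w^{p-1-\delta}.
\end{equation}
The right side belongs to $\Cc$. Indeed, it equals $\chi$ in case B and $w^{2p-1}$ if $\alpha=0$, and it is a product of nonnegative elements of $\Cc$ if $p\ge2$. Since $w$ and $-1/W$ lie in $\Cc$, Lemma~\ref{Lem4.1}(ii) gives $[(w-[w]_R)/W]_R\le0$. Bounding the concave increasing function $t^{1-\delta}$ by its tangent at $[w]_R$, we obtain
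\begin{equation}\label{eq5.3}
[w^{1-\delta}]_R\le[w]_R^{1-\delta},\qquad
[w^{1-\delta}/W]_R\le[w]_R^{1-\delta}[1/W]_R\qquad(0<R\le\infty).
\end{equation}

(a) Suppose that $w(R)=[w]_R=:c$. We claim that
\begin{equation}\label{eq5.4}
\Hc(w^{-\delta}\Ac_\Lambda w)(R)\le0.
\end{equation}
Put $a=a_{k_\Lambda}$ and split the integral defining $\Ac_\Lambda w$ at $|y|=R$. The inner part contributes to $\int_{B_R}w^{-\delta}\Ac_\Lambda w\dd\mu$ the amount
\begin{equation}\label{eq5.5}
\frac12\iint_{B_R\times B_R}k_\Lambda(x-y)u(x)u(y)\bigl(w(x)^{-\delta}-w(y)^{-\delta}\bigr)\bigl(w(x)-w(y)\bigr)\dd x\dd y\le0.
\end{equation}
Its contribution to the value at $R$ is
\[
\frac{c^{-\delta}}{F(R)}\int_{B_R}\frac{a(R,|y|)}{F(y)}\bigl(c-w(y)\bigr)\dd\mu(y)\ge0,
\]
by Lemma~\ref{Lem2.1}(i) and \eqref{eq4.1}.

For the outer part, fix $|y|>R$ and put
\[
b(r)=\frac{a(r,|y|)}{F(r)},\qquad \varphi(t)=t^{1-\delta}-w(y)t^{-\delta}.
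\]
The function $b$ is nondecreasing on $[0,R]$, and $\varphi$ is concave and increasing. Also $\varphi(c)\ge0$, since $w(y)\le c$ by Lemma~\ref{Lem4.1}(i). Therefore, by \eqref{eq4.1},
\[
[b\,\varphi(w)]_R\le\varphi(c)[b]_R+\varphi'(c)[b(w-c)]_R\le b(R)\varphi(w(R)).
\]
Integration against $u(y)\dd y$ completes the proof of \eqref{eq5.4}.

Let $\Lambda\to\infty$ and apply $\Hc$ to \eqref{eq5.2} at $R$. By \eqref{eq5.3}, \eqref{eq5.4} and Proposition~\ref{Prop3.5}, the left side gives at most
\[
(\omega-1)c^{1-\delta}\,\Hc(1/W)(R)<0.
\]
The right side gives a nonnegative number, which is a contradiction.

(b) By Lemma~\ref{Lem4.1}(i), $w$ and $\chi$ are maximal at the origin. By the same lemma and Proposition~\ref{Prop3.5}, $W(x)<W(0)$ for $x\ne0$. The function $\phi=w(0)u-v$ is nonnegative, vanishes at the origin, and solves
\[
((-\Delta)^s+\omega)\phi=FS,\qquad S=w(0)\Bigl(1+\frac{\omega-1}W\Bigr)-\chi w^{p-1}.
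\]
We have $S(x)>S(0)$ for $x\ne0$. Since $D_\Lambda\phi(0)\le0$, we also have $S(0)\le0$. As $F\le F(0)$, the function $\Xi=FS-F(0)S(0)$ is positive away from the origin. It lies in $C_b^2$ by Lemma~\ref{Lem2.3}(ii), because $FS=w(0)(F+(\omega-1)u)-(I_\alpha*v^p)v^{p-1}$. Now $\phi-G_\omega*\Xi$ is constant, so Lemma~\ref{Lem2.1}(iii) gives $-u(0)\Delta w(0)=\Delta\phi(0)>0$.

(c) There is nothing to prove if $m=\infty$. Let $m<\infty$ and $\bar w=[w]_\infty$, so that $w_\infty\le\bar w$. Rescaling \eqref{eq2.5} for $\tilde u$, we find that $\ell_v=\lim|x|^mv=w_\infty\ell$ satisfies
\[
\omega\ell_v=\iota_1\|v\|_p^p\,\ell_v^{p-1}+\iota_2c_*\|v\|_1.
\]
Put $\eta=\iota_1\|u\|_p^p\ell^{p-2}\in[0,1]$. Divide by $\ell$ and use \eqref{eq2.5} for $u$ to get
\begin{equation}\label{eq5.6}
\omega w_\infty=\eta\frac{\|v\|_p^p}{\|u\|_p^p}w_\infty^{p-1}+(1-\eta)\frac{\|v\|_1}{\|u\|_1}
\le\eta\,[\chi]_\infty\bar w^{p-1}+(1-\eta)\bar w.
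\end{equation}
For the inequality we used $[w^p]_\infty=[\chi]_\infty$ and let $R\to\infty$ in \eqref{eq4.1}, with $(b,g)=(1/V,w^p)$ and $(b,g)=(1/F,w)$.

If $\eta=0$, then \eqref{eq5.6} gives $w_\infty\le\bar w/\omega<\bar w$. If $\eta>0$, we are in case B, and $w$ is bounded above and below by positive constants. The symmetrization \eqref{eq5.5}, now over $\R^d\times\R^d$, gives $[w^{-\delta}\Ac_\Lambda w]_\infty\le0$. This passes to the limit, because $F\Ac_\Lambda w$ converges boundedly and $u\in L^1$. Averaging \eqref{eq5.2} and using \eqref{eq5.3}, we obtain
\[
[\chi]_\infty\le\bar w^{2-p}\bigl(1+(\omega-1)[1/W]_\infty\bigr)<\omega\bar w^{2-p},
\]
since $[1/W]_\infty=\|u\|_2^2/\|u\|_{H^s}^2<1$. Now \eqref{eq5.6} gives $\omega w_\infty<\omega\bar w$.
\end{proof}

\begin{proposition}\label{Prop5.2}
For every $\lambda\ge1$ we have $w_\lambda\in\Cc$.
\end{proposition}

\begin{proof}
We begin with large $\lambda$ and omit the factor $\lambda^\beta$. Since $\int_{B_{1/\lambda}}w\dd\mu\ge c\lambda^{-d}$, there is $c_0>0$, independent of $\lambda$, such that
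\[
[w]_R\ge c_0\bigl(\lambda\min\{R,1\}\bigr)^{-d}\qquad(R\ge1/\lambda).
\]
By Lemma~\ref{Lem2.3}(i), $t^d\tilde u(t)\to0$ as $t\to\infty$. We can therefore fix $M\ge1$ such that
\[
w(R)\le\tilde u(\lambda R)/u(1)\le c_0(\lambda R)^{-d}\qquad(M/\lambda\le R\le1).
\]
The same lemma gives $\sup_{R\ge1}w(R)=o(\lambda^{-d})$ as $\lambda\to\infty$. Thus $\Hc w\ge0$ on $[M/\lambda,\infty)$ for large $\lambda$. By Lemma~\ref{Lem2.3}(ii), $\tau_u$ is bounded and $\tau_{\tilde u}\ge c_M>0$ on $(0,M]$. Hence $w'/w\le(C-c_M\lambda^2)r\le0$ on $[0,M/\lambda]$ for large $\lambda$, and so $w\in\Cc$.

The set of $\lambda>1$ with $w_\lambda\in\Cc$ is thus nonempty, and it is closed in $(1,\infty)$. To see that it is open, consider
\[
(\lambda,R)\longmapsto(1+R^{-2})\,\Hc w_\lambda(R).
\]
This function extends continuously to $(1,\infty)\times[0,\infty]$. Its value is $-\Delta w_\lambda(0)/(d(d+2))$ at $R=0$ and $[w_\lambda]_\infty-(w_\lambda)_\infty$ at $R=\infty$. If $w_\lambda\in\Cc$, it is positive on the compact set $\{\lambda\}\times[0,\infty]$ by Proposition~\ref{Prop5.1}, and hence also for nearby $\lambda$. So the set is all of $(1,\infty)$. The case $\lambda=1$ follows by continuity.
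\end{proof}

\begin{proposition}\label{Prop5.3}
The spectrum of $\Tc$ on $X_0$ lies in $[0,1]$, and $\Tc$ has no nonzero fixed point in $X_0$.
\end{proposition}

\begin{proof}
Order $X_0$ through the isometry $\Hc$. By Lemma~\ref{Lem4.1}(iv), Proposition~\ref{Prop4.2} and density, $\Pc$ and $\Rc$ preserve positivity in this order.

Take $\tilde u=u$. Then $w_1=1$, so Proposition~\ref{Prop5.2} gives
\[
\vartheta:=\partial_\lambda w_\lambda\big|_{\lambda=1}=\beta+\frac{x\cdot\nabla u}u\in\Cc.
\]
For $f\in\{u,u^p,F\}$, Lemma~\ref{Lem2.3} shows that $x\cdot\nabla f$ is bounded, and monotonicity gives $\|x\cdot\nabla f\|_1=d\|f\|_1$. Hence $\vartheta\in L^2(\mu)$, and the dilations of these three functions are $C^1$ curves in $L^r$ for $1\le r<\infty$. We may therefore differentiate
\[
v_\lambda=G*\bigl((I_\alpha*v_\lambda^p)v_\lambda^{p-1}-(\lambda^{2s}-1)v_\lambda\bigr)
\]
at $\lambda=1$. This gives $\vartheta-\Tc\vartheta=2s\Rc(-1/W)$.

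Put $\vartheta_0=\vartheta-[\vartheta]_\infty\in X_0$. Since $\Tc$ maps constants to constants, Proposition~\ref{Prop4.2} yields
\[
\Hc(\vartheta_0-\Tc\vartheta_0)=2s\,\Hc\Rc(-1/W)>0.
\]
As $\Hc\Tc\vartheta_0\ge0$, we also have $\Hc\vartheta_0>0$. Lemma~\ref{Lem3.1} now gives the spectral bound. If $g\in X_0$ and $\Tc g=g$, then $g^*=\Hc^{-1}|\Hc g|$ satisfies $0\le g^*\le\Tc g^*$ in the order of $X_0$. The same lemma gives $\ip{\Mc g^*}{\vartheta_0-\Tc\vartheta_0}_\mu=0$. Since $\Mc g^*\ge(p-1)g^*$ in this order, $g^*=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm1.1} and \ref{Thm1.3}]
By Lemmas~\ref{Lem2.2} and \ref{Lem2.3}, positive solutions exist, and each is radial and strictly decreasing about some point. Let $u$ and $\tilde u$ be centered positive solutions. Proposition~\ref{Prop5.2} at $\lambda=1$ and Lemma~\ref{Lem4.1}(i) show that $\tilde u/u$ is maximal at the origin. The same holds for $u/\tilde u$. Thus $\tilde u=cu$, and the equation forces $c=1$. This proves uniqueness, and Theorem~\ref{Thm1.3} follows from Proposition~\ref{Prop3.4}. From now on $u=Q$.

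Let $E$ be the spectral subspace of $\Tc$ for $[1,\infty)$. It is invariant under reflections that fix the origin. It contains the constants, with eigenvalue $2p-1>1$, and the functions $\partial_{x_j}Q/Q$, with eigenvalue one. Let $g\in E$ be orthogonal to the latter functions. For every $e$, the odd part of $g$ lies in $E\cap X_e$. By Lemma~\ref{Lem3.2} it is a multiple of $\partial_eQ/Q$, and so it vanishes. Thus $g$ is radial, and Proposition~\ref{Prop5.3} shows that it is constant. Therefore
\[
E=\spanop\{1,\partial_{x_1}Q/Q,\ldots,\partial_{x_d}Q/Q\}.
\]

Define $J:H^s\to L^2(\mu)$ by $Jh=h/Q$. It is bounded by \eqref{eq2.4}. Its adjoint is $J^*g=G*(Fg)$, so $JJ^*=\Rc$. By \eqref{eq3.1}, the form of $L_+$ is represented on $H^s$ by $1-B^*B$, where $B=\Mc^{1/2}J$. The operators $B^*B$ and $BB^*$ are unitarily equivalent on the orthogonal complements of their kernels, and $BB^*$ is similar to $\Tc$. Hence $L_+$ has Morse index one and a kernel of dimension $d$. This kernel contains the functions $\partial_{x_j}Q=G*\partial_{x_j}F\in H^s$, which therefore span it.

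If $L_-h=0$, then $g=h/Q$ satisfies $\Rc g=g$. Since
\[
\ip{g}{g-\Rc g}_\mu=\frac12\iint G(x-y)F(x)F(y)\bigl(g(x)-g(y)\bigr)^2\dd x\dd y,
\]
the function $g$ is constant. Conversely, $L_-Q=0$.

Finally, every nonzero solution $f$ satisfies $\|f\|_{H^s}^2=\Dc(f)$. Its action is therefore a strictly decreasing function of the quotient $\Dc(f)/\|f\|_{H^s}^{2p}$. By Lemma~\ref{Lem2.2}, the ground states are exactly the solutions that maximize this quotient, and $Q$ is one of them. If $f$ is a ground state, then $|f|$ is also a maximizer and has the same norm. So $|f|$ is a positive solution, and $|f|=Q$ after a translation. The real and imaginary parts of $f$ then lie in $\ker L_-$, whence $f=e^{i\theta}Q$.
\end{proof}

\end{document}
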